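\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algo}[theorem]{Algorithm}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\PV}{\mathsf{PV}}
\newcommand{\BCH}{\mathsf{BCH}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\mat}[1]{\mathsf{#1}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\corr}{corr}
\DeclareMathOperator{\dsum}{dsum}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\tr}{tr}

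\title{Near-Linear Time List Decoding of Direct Sum Codes,\\ Up To and Beyond the Johnson Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct direct sum liftings with high rate and fast list decoding. For every small $\eps$ and every $\beta\in[\eps^2,\eps]$, our lifting turns any good linear base code with a unique decoder into a code of bias $\beta$ and rate $\beta\eps^{2+o(1)}$ that is list decodable from a $(1-\eps)/2$ fraction of errors. For fixed $\eps$, the decoder takes randomized near-linear time and makes a constant number of calls to the base decoder.

The case $\beta=\eps^2$ gives explicit codes near the Gilbert--Varshamov bound that are list decodable up to the Johnson radius in near-linear time. At this rate, that radius had been reached only through the Sum-of-Squares hierarchy [Richelson and Roy, FOCS 2023]. A variant of the case $\beta=\eps$ encodes $n$ bits into $O(n/\eps^{3+\zeta})$ bits, for any constant $\zeta>0$, with construction and decoding time $\poly(n/\eps)$. This improves both of the bounds $O(n/\eps^{5+\zeta})$ and $O(n^3/\eps^{3+\zeta})$ of [Guruswami and Rudra, CCC 2008].

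The construction uses no expander walks. We place a low-degree polynomial at every internal node of a forest, and label each leaf by the evaluations seen on the path to it. The bias is bounded by counting roots, and the decoder passes weights from the leaves to the top of the forest.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\Cc_1\subseteq\F_2^n$ be a code of constant rate and distance, and let $X$ be a collection of subsets of $[n]$. The \emph{direct sum lifting} of $\Cc_1$ on $X$ replaces each codeword by its parities on the sets of $X$. A well-chosen $X$ pushes the distance close to $1/2$. We would like $X$ to be explicit and small, and we would like the lifted code to be efficiently list decodable from a $(1-\eps)/2$ fraction of errors.

Alev, Jeronimo, Quintana, Srivastava and Tulsiani~\cite{AJQST20} showed that a unique decoder for $\Cc_1$ suffices for this task when $X$ consists of the walks on an expander or the faces of a high-dimensional expander. With walks they obtained rate $\eps^{O(\log(1/\eps))}$ and decoding time $n^{\poly(1/\eps)}$. Their method was then extended~\cite{JQST20} to the codes of Ta-Shma~\cite{TS17}, which have bias $\beta$ and rate $\beta^{2+o(1)}$ and so nearly meet the Gilbert--Varshamov (GV) bound.

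The rate and the running time have since been improved separately. Jeronimo, Srivastava and Tulsiani~\cite{JST21} decode Ta-Shma's codes in near-linear time, but their list decoder needs $\eps\ge 2^{-\Theta(\log^{1/6}(1/\beta))}$, so the rate is only quasi-polynomial in $\eps$. Richelson and Roy~\cite{RR23} reach the Johnson radius $\eps\approx\sqrt\beta$, and hence rate $\eps^{4+o(1)}$, but they use the Sum-of-Squares hierarchy and take time $n^{O_\eps(1)}$. We give a new collection $X$ that achieves near-linear time at the Johnson radius. It also achieves a higher rate at the same radius if a larger bias is acceptable.

\medskip\noindent\textbf{Our Results.}\enspace
Below, $o(1)$ stands for $O\big(\sqrt{\log\log(1/\eps)/\log(1/\eps)}\big)$. The formal version of the main theorem is Theorem~\ref{thm:main}.

\begin{theorem}[Direct Sum Lifting on Forests (Informal)]\label{thm:intro}
Let $\delta>0$ be a constant, let $\eps$ be sufficiently small, and let $\beta\in[\eps^2,\eps]$. For all large $n$ there is an explicit collection $X$ of subsets of $[n]$, each of size $O_\eps(1)$, with the following property. Suppose a linear code $\Cc_1\subseteq\F_2^n$ of rate $r_1$ can be uniquely decoded from $\delta n$ errors in time $f(n)$. Then its direct sum lifting on $X$ satisfies:
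\begin{itemize}
\item{[Efficient List Decoding]} All codewords within distance $(1-\eps)/2$ of a given word can be found in randomized time $O_\eps(\widetilde O(n)+f(n))$.
\item{[Rate]} The rate is at least $r_1\cdot\beta\eps^{2+o(1)}$.
\item{[Bias]} The bias is at most $\beta$, so the distance is at least $(1-\beta)/2$.
\end{itemize}
\end{theorem}

The Johnson radius for distance $(1-\beta)/2$ is $(1-\sqrt\beta)/2$. Taking $\beta=\eps^2$ and the linear-time base code of Spielman~\cite{Spi96} gives the following.

\begin{corollary}[Johnson Radius Near the GV Bound]\label{cor:gv}
There are explicit binary linear codes of bias at most $\beta$ and rate $\beta^{2+o(1)}$ that, at block length $N$, can be encoded in time $O_\beta(N)$ and list decoded up to radius $(1-\sqrt\beta)/2$ in randomized time $\widetilde O_\beta(N)$.
\end{corollary}

For $\beta>\eps^2$ the radius in Theorem~\ref{thm:intro} exceeds the Johnson radius of the designed distance. At $\beta=\eps$ the rate is $\eps^{3+o(1)}$, against $\eps^{4+o(1)}$ in~\cite{RR23}. For $\beta=\eps^c$ with $1<c<2$, the best earlier rates that we know of for explicit codes with this bias and this efficient decoding radius are $\eps^{4+o(1)}$ from~\cite{RR23} and about $\beta^3$ from concatenation~\cite{GR08a}. Our rate is polynomially larger than both.

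The constant hidden in $O_\eps(\cdot)$ is large. If we choose the base code ourselves, the running time can be made polynomial in $1/\eps$ as well (Theorem~\ref{thm:poly}).

\begin{theorem}[Fully Polynomial Time (Informal)]\label{thm:intropoly}
Let $\zeta>0$ be a constant. For all $n$ and $\eps$ there is a binary linear code of dimension $n$ and length $O(n/\eps^{3+\zeta})$ that can be constructed deterministically, and list decoded up to radius $(1-\eps)/2$ by a randomized algorithm, in time $\poly(n/\eps)$.
\end{theorem}

Under the same time bound, Guruswami and Rudra~\cite{GR08b} obtained length $O(n/\eps^{5+\zeta})$ or $O(n^3/\eps^{3+\zeta})$. Our construction also gives codes over large alphabets (Corollary~\ref{cor:large}).

\begin{corollary}[Large Alphabets (Informal)]
There are explicit codes of distance $1-\eps^2$, rate $\eps^{2+o(1)}$ and alphabet size $\eps^{-2-o(1)}$ that can be list decoded up to radius $1-\eps$ in near-linear time.
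\end{corollary}

For this distance, the Singleton and Plotkin bounds show that both the rate and the alphabet size are optimal up to a factor $\eps^{o(1)}$. The designed distance of algebraic-geometric codes requires an alphabet of size about $\eps^{-4}$.

\begin{remark}[What is not proved]\label{rem:short}
Random codes are list decodable up to radius $(1-\eps)/2$ at rate $\Theta(\eps^2)$, and one would most like an explicit code of that rate. We do not obtain one. In particular we do not improve the exponent $3$, which Guruswami and Rudra~\cite{GR08a} achieved for fixed $\eps$. Appendix~\ref{app:limit} shows that $O(\beta\eps^2)$ is the best possible rate for a linear concatenated code whose inner rate is below capacity, so going further needs a different kind of code. Also, our sets are larger than the sets of size $O(\log(1/\eps))$ in~\cite{AJQST20}, and we give no new decoder for Ta-Shma's codes themselves.
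\end{remark}

\noindent\textbf{Our techniques.}\enspace
We first encode the base codeword into many symbols of $M=\poly\log(1/\eps)$ bits, so that any $n\poly\log(1/\eps)$ of them determine it. We then place these symbols on the internal nodes of a forest of $d$-ary trees and read each one as a polynomial of degree less than $M$ over $\F_d$. The edge to the child $a\in\F_d$ carries the value of this polynomial at $a$. A nonzero polynomial has fewer than $M$ roots, so the number of all-zero paths grows by a factor of about $M$ per level, while the number of paths grows by a factor $d\gg M$. This gives a code whose alphabet is almost as small as its distance permits, and concatenating it with the Hadamard code comes close to the GV bound. The decoder follows the same count with weights in place of zeros. Section~\ref{sec:strategy} has more detail.

\medskip\noindent\textbf{Related work.}\enspace
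The closest results are those of~\cite{RR23,JST21,GR08b} described above. The idea of pairing an $\ell_p$ soft decoder for Parvaresh--Vardy codes~\cite{PV05} with a moment bound for dual BCH codes is due to~\cite{GR08b}. Our forest provides such an outer code with a rate that does not depend on $n$. We use Parvaresh--Vardy codes in the form given by Guruswami, Umans and Vadhan~\cite{GUV09}, and we distribute symbols over expanders as in~\cite{ABNNR92,AEL95}. The weights that we put on prefixes resemble those of the Goldreich--Levin and Kushilevitz--Mansour algorithms~\cite{GL89,KM93}.

Srivastava and Tulsiani~\cite{ST25} and Jeronimo and Singh~\cite{JS25} showed that local lists on the vertices of an expander can be combined into global codewords in near-linear time. Lemma~\ref{lem:stars} is a statement of this type, and we claim no novelty for it. We include a short spectral proof based on the local-to-global correlation argument of~\cite{BRS11}. For fixed $\eps$, the endpoint $\beta=\eps$ of Theorem~\ref{thm:intro} is close to what one gets by concatenating their codes as in~\cite{GR08a}. The forest is needed for $\beta<\eps$ and for Theorem~\ref{thm:intropoly}.

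Other constructions near the GV bound are due to Blanc and Doron~\cite{BD22}, Cohen and Cohen~\cite{CC26}, and Hsieh, Mohanty and Zhang~\cite{HMZ26}, all based on walks. Our $o(1)$ term is smaller than Ta-Shma's, but that term was already reduced in~\cite{CC26}, and we do not claim to improve on their bound. Over large alphabets, Li and Mao~\cite{LM24} obtain optimal rate up to a constant factor with linear-time unique decoding, using an alphabet of quasi-polynomial size.

\section{Preliminaries}\label{sec:prelim}

\subsection{Codes and Lifts}

For $y,y'\in\F_2^N$ let $\corr(y,y')=\E_i(-1)^{y_i+y'_i}$. The words are within relative distance $(1-\eps)/2$ exactly when $\corr(y,y')\ge\eps$. We write $\bias(y)=|\corr(y,0)|$. A linear code has bias at most $\beta$ if all its nonzero words do.

\begin{definition}[Direct Sum Lifting]
For a multiset $X$ of subsets of $[n]$ and $z\in\F_2^n$, let $\dsum_X(z)=\big(\sum_{i\in\mathfrak s}z_i\big)_{\mathfrak s\in X}$.
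\end{definition}

The sets may have different sizes. To get tuples of one length, append a zero coordinate to the base code and pad every set with copies of it.

We call $\Cc_1$ \emph{$\delta$-decodable in time $f(n)$} if some algorithm returns a codeword or fails within time $f(n)$ on every input, and returns $z$ whenever the input is within relative distance $\delta$ of $z\in\Cc_1$. The nonzero words of such a linear code have weight more than $\delta n$.

\subsection{Expanders}

\begin{fact}[\cite{MSS15,Coh16}]\label{fact:ram}
For all $n_1\ge1$ and $D\ge3$ one can construct, in deterministic time $\poly(n_1,D)$, a $D$-regular bipartite multigraph with $n_1$ vertices on each side whose normalized second singular value is $\lambda\le2/\sqrt D$.
\end{fact}

Attach vectors $\xi_u$ and $\xi_v$ to the left and right vertices of this graph. The expander mixing lemma states that
\begin{equation}\label{eq:eml}
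\Big|\frac1D\sum_{\text{edges }uv}\langle\xi_u,\xi_v\rangle-\frac1{n_1}\Big\langle\sum_u\xi_u,\sum_v\xi_v\Big\rangle\Big|\le\lambda\Big(\sum_u\|\xi_u\|^2\sum_v\|\xi_v\|^2\Big)^{1/2}.
\end{equation}
In particular, if no edge joins a left set of density $a$ to a right set of density $a'$, then $aa'\le4/D$.

\subsection{Parvaresh--Vardy Codes}

Let $\F$ be a finite field of characteristic $2$, let $k\ge2$ and $m\ge1$, and let $H\ge2$ be a power of two. Fix an irreducible $I\in\F[x]$ of degree $k$. For $P\in\F[x]$ of degree less than $k$ and $a\in\F$, define
\[
\PV_{k,m,H}(P,a)=\big(P_0(a),\dots,P_{m-1}(a)\big),\qquad P_i=P^{H^i}\bmod I .
\]
This is $\F_2$-linear in $P$, and its first entry is $P(a)$. In characteristic $2$, irreducible polynomials and roots of polynomials can be found in deterministic polynomial time~\cite{Sho90,Ber70}.

\begin{lemma}[\cite{PV05,GUV09}]\label{lem:pv}
Let $A\ge1$ and $1\le s\le H$ be integers, and let $S\subseteq\F\times\F^m$ satisfy $|S|<As^m$. Fewer than $H^m$ polynomials $P$ of degree less than $k$ have $(a,\PV_{k,m,H}(P,a))\in S$ for at least $A+m(s-1)k$ values of $a$. They can be found in time $\poly(A,k,H^m,\log|\F|)$.
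\end{lemma}

\begin{proof}
By linear algebra, some nonzero polynomial $G(x,y_0,\dots,y_{m-1})$ of degree less than $A$ in $x$ and less than $s$ in each $y_i$ vanishes on $S$. Since $I$ has no root in $\F$, we may divide by powers of $I$ and assume that $I\nmid G$. For $P$ as in the statement, $G(x,P_0,\dots,P_{m-1})$ has more roots than its degree, so it is zero. Hence $P$ is a root of $G(x,Z,Z^H,\dots,Z^{H^{m-1}})$, viewed as a polynomial in $Z$ over the field $\F[x]/(I)$. This polynomial has degree less than $H^m$. It is nonzero because $s\le H$ and $I\nmid G$.
\end{proof}

\subsection{Dual BCH Codes}

Let $B\ge2$ be a power of two and let $p$ be even. For $v\in\F_B^{p/2}$ and $j\in\F_B^*$ put $\BCH(v)_j=\operatorname{Tr}\big(\sum_{i=1}^{p/2}v_ij^{2i-1}\big)\in\F_2$. The next fact combines the BCH bound with the Weil--Carlitz--Uchiyama bound.

\begin{fact}[{see \cite[Chapter 9]{MS77}}]\label{fact:bch}
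For uniformly random $v$, the bits $\BCH(v)_j$ are uniform and $p$-wise independent. For $v\neq0$, the word $\BCH(v)$ has bias at most $\frac{(p-2)\sqrt B+1}{B-1}\le\frac{2p}{\sqrt B}$.
\end{fact}

\subsection*{Notation}

Logarithms are in base $2$. We write
\[
\Lambda=\lceil\log(1/\eps)\rceil,\qquad\alpha=\sqrt{(\log\Lambda)/\Lambda},
\]
so that $\eps^{-O(\alpha)}=2^{O(\sqrt{\Lambda\log\Lambda})}$. This factor absorbs $\poly(\Lambda)$. Randomized algorithms succeed with probability at least $0.99$. Intermediate decoders may output a superset of the list they are asked for. We remove the extra words at the end by re-encoding them.

\section{Proof Strategy and Organization}\label{sec:strategy}

\paragraph{Bias.} Suppose a linear code over an alphabet of size $q$ has length about $nq$, and each nonzero word has only about $n$ zeros. Concatenating it with the Hadamard code gives length about $nq^2$ and bias about $1/q$, as in the GV bound. Codes with this length and this number of zeros are easy to build when the symbols may have $M=\poly\log q$ bits. The difficulty is to shrink the symbols to $\log q$ bits.

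Take about $n$ trees of arity $d$ and height $h$, where $d^h=q$, and put the long symbols on the internal nodes as polynomials. Label a leaf by the $h$ evaluations on its path. The label has exactly $\log q$ bits. A node with label zero has fewer than $M$ children with label zero, unless its own polynomial is zero, which happens at only about $n$ nodes. So at most about $ndM^h$ leaves have label zero. Taking $\log d\approx\sqrt{\log q\log\log q}$ makes $dM^h=q^{o(1)}$.

\paragraph{List Decoding.} The received bits at a leaf give a weight to each possible label, namely the absolute value of a Fourier coefficient. We give each possible label of an internal node the root mean square of the weights below it. At a node $w$, there are two cases. Either the true weight at the children is on average smaller than at $w$ by a factor of about $\sqrt d$, or soft decoding places the true polynomial of $w$ in a short list. If the second case is rare, the codeword has correlation at most about $1/\sqrt q$ with the received word. Otherwise we have enough correct lists to recover the codeword from its long symbols.

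\paragraph{Beyond the Johnson radius.} On the upper levels of the forest we use Parvaresh--Vardy codes and $\ell_p$ averages. This improves the factor $\sqrt d$ to $d^{1-1/p}$, at the price of longer labels. We encode that part of the label by a dual BCH code, which is short but has a larger bias than the Hadamard code. The numbers of levels of the two kinds determine $\beta$ and $\eps$.

\subsection*{Organization of Results}

Section~\ref{sec:spread} builds the code with long symbols from a simpler object, a block encoding. Section~\ref{sec:forest} defines and analyzes the forest. Section~\ref{sec:framework} turns it into a binary code and sets the parameters. Sections~\ref{sec:inst1} and~\ref{sec:inst2} supply two block encodings, which give Theorems~\ref{thm:intro} and~\ref{thm:intropoly}. Between them, Section~\ref{sec:large} treats large alphabets.

\section{Spreading a Block Encoding}\label{sec:spread}

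Let $\Cc_1$ be a binary linear code. The only access to $\Cc_1$ that we need is an encoding that can be list recovered when most of the lists are correct.

\begin{definition}[Block Encoding]
Let $D$ be a power of two. A linear map $Y\colon\Cc_1\to(\F_2^D)^U$ is a \emph{$(\gamma,L)$-block encoding} if it has the following two properties.
\begin{enumerate}
\item For every nonzero $z$, more than $\gamma|U|$ of the blocks $Y_u(z)$ are nonzero.
\item It has a decoder which, given a list of at most $L$ blocks for each $u\in U$, finds every $z$ such that $Y_u(z)$ is in its list for all but at most $\gamma|U|$ of the $u$.
\end{enumerate}
\end{definition}

From it we build an encoding with short symbols that can be list recovered when very few lists are correct.

\begin{definition}[Spread Encoding]
A linear map $E\colon\Cc_1\to(\F_2^M)^V$ is \emph{$(K,\rho)$-spread} if it has the following two properties.
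\begin{enumerate}
\item For every nonzero $z$, fewer than $K$ of the symbols $E_w(z)$ are zero.
\item It has a decoder which, given a list $\Ll_w$ of at most $\rho$ symbols for each $w\in V$, finds every $z$ such that $E_w(z)\in\Ll_w$ for at least $K$ of the $w$.
\end{enumerate}
\end{definition}

We arrange $V$ in rows. The correct positions may fill a few rows or be scattered over many, so we use one expander for each possibility.

\begin{lemma}[Spreading lemma]\label{lem:spread}
Let $\gamma\in(0,1)$, $c=\lceil4/\gamma\rceil$ and $\rho=2^J$ with $J\ge1$. Every $(\gamma,2c\rho^3)$-block encoding $Y$ yields a $(K,\rho)$-spread encoding $E$ with
\[
|V|=\rho D|U|,\qquad K=(J+2)(2J+1)\,cD|U|,\qquad M=2J(J+1)\log(\rho D).
\]
Each symbol of $E$ is a linear function of at most $2c\rho$ blocks of $Y$. The decoder of $E$ uses $|U|\poly(c\rho D)$ operations and one call to the decoder of $Y$.
\end{lemma}

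\begin{proof}
Let $\F$ be the field of size $\rho D$, let $V=U\times\F$, and let $m=2J$. For $0\le j\le J$ let $G_j$ be the graph of Fact~\ref{fact:ram} of degree $c2^j$, with both sides equal to $U$. By~\eqref{eq:eml},
\begin{equation}\label{eq:cover}
\text{any $2^{-j}|U|$ left vertices of $G_j$ are adjacent to all but at most $\gamma|U|$ right vertices.}
\end{equation}
The blocks of $Y(z)$ at the neighbors of $u$ in $G_j$ contain $k_j=c2^jD$ bits. Let $P_{u,j}\in\F[x]$ have these bits as its coefficients, and define
\[
E_{(u,a)}(z)=\big(\PV_{k_j,m,2}(P_{u,j},a)\big)_{0\le j\le J}.
\]

Consider any set of at least $K$ positions, with $t_u$ of them in the row $\{u\}\times\F$. We claim that
\begin{equation}\label{eq:scale}
\text{for some $j$, at least $2^{-j}|U|$ rows have $t_u\ge(m+1)k_j$.}
\end{equation}
Put $\tau=(m+1)cD$, so that $(m+1)k_j=\tau2^j$. Since $t_u\le\rho D<\tau2^{J+1}$, we have $t_u\le\tau+\sum_{j=0}^J\tau2^j\mathbf 1[t_u\ge\tau2^j]$. If~\eqref{eq:scale} failed, summing over $u$ would give $\sum_ut_u<(J+2)\tau|U|=K$.

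Suppose $E(z)$ has $K$ zero symbols. For $j$ and the rows $u$ given by~\eqref{eq:scale}, the polynomial $P_{u,j}$ has at least $k_j$ roots, so it is zero. By~\eqref{eq:cover} at most $\gamma|U|$ blocks of $Y(z)$ are nonzero, and hence $z=0$.

To decode, fix $u$ and $j$. The $j$th components of the lists in row $u$ form a set of at most $\rho^2D<k_j2^m$ points of $\F\times\F^m$. Lemma~\ref{lem:pv} with $A=k_j$ and $s=2$ gives fewer than $\rho^2$ polynomials, and they include $P_{u,j}$ if the row has $(m+1)k_j$ correct lists. Each polynomial with binary coefficients proposes a block for each neighbor of $u$ in $G_j$. A right vertex receives at most $\sum_jc2^j\rho^2\le2c\rho^3$ proposals in total. If $K$ lists are correct for $z$, then by~\eqref{eq:scale} and~\eqref{eq:cover} all but at most $\gamma|U|$ vertices receive their true block. The decoder of $Y$ then finds $z$.
\end{proof}

\section{Forest Codes}\label{sec:forest}

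Throughout this section $E\colon\Cc_1\to(\F_2^M)^V$ is $(K,\rho)$-spread, with $M\ge2$. We fix $d=2^b\ge2$, a height $h\ge1$, and integers $p=p_1\ge p_2\ge\dots\ge p_h\ge2$ such that
\begin{equation}\label{eq:fit}
2Kd^h\le|V|\qquad\text{and}\qquad d^{ph}\le\rho .
\end{equation}

The nodes of depth $i$ form the set $W_i=[dK]\times\F_d^i$, for $0\le i\le h$. The children of $w$ are the nodes $wa$ with $a\in\F_d$, and $W_h$ is the set of leaves. There are at most $2Kd^h$ internal nodes, and we identify them with distinct elements of $V$.

For $y\in\F_2^M$ let $P_y\in\F_d[x]$ be the polynomial of degree less than $M$ with coefficient vector $y$. For $1\le i\le h$ let $\Sigma_i=\F_d^{p_i-1}$ and
\[
R_i(y,a)=\PV_{M,\,p_i-1,\,d}(P_y,a)\in\Sigma_i .
\]
When $p_i=2$ this is just $P_y(a)$.

\begin{definition}[Forest Code]
Given $z\in\Cc_1$, each node $w\in W_i$ receives a label $x_w\in\Sigma_1\times\dots\times\Sigma_i$. Roots have the empty label, and
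\[
x_{wa}=\big(x_w,\;R_i(E_w(z),a)\big)\qquad\text{for }w\in W_{i-1},\ a\in\F_d.
\]
The \emph{forest encoding} of $z$ is $(x_w)_{w\in W_h}$. It is $\F_2$-linear in $z$.
\end{definition}

\subsection{Distance}

Both the distance and the decoder rest on the following lemma.

\begin{lemma}[Propagation lemma]\label{lem:prop}
Let $\phi$ map the nodes to $[0,1]$, and let $\theta_1,\dots,\theta_h\ge1/d$. Call $w\in W_{i-1}$ \emph{exceptional} if $\E_a\phi(wa)>\theta_i\phi(w)$. If at most $K$ nodes are exceptional, then
\[
\E_{w\in W_h}\phi(w)\le2\,\theta_1\cdots\theta_h .
\]
\end{lemma}

\begin{proof}
Let $F_i$ be the average of $\phi$ on $W_i$, and let $K_i$ be the number of exceptional nodes in $W_{i-1}$. Since $|W_{i-1}|=Kd^i$ and $d^{-i}\le\theta_1\cdots\theta_i$,
\[
F_i\le\theta_iF_{i-1}+\frac{K_i}{Kd^i}\le\theta_iF_{i-1}+\frac{K_i}K\,\theta_1\cdots\theta_i .
\]
Thus $F_h/(\theta_1\cdots\theta_h)\le F_0+\sum_iK_i/K\le2$.
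\end{proof}

\begin{corollary}[Zeros]\label{cor:zeros}
Let $z\neq0$ and $0\le g\le h$. The last $g$ entries of $x_w$ all vanish for at most a $2(M/d)^g$ fraction of the leaves $w$.
\end{corollary}

\begin{proof}
Let $\phi(w)$ indicate that all entries of $x_w$ after the first $h-g$ vanish. Take $\theta_i=1$ for $i\le h-g$ and $\theta_i=M/d$ otherwise. A nonzero $P_y$ has fewer than $M$ roots, so every exceptional node has $E_w(z)=0$. There are fewer than $K$ such nodes, and Lemma~\ref{lem:prop} applies.
\end{proof}

\subsection{Soft Decoding}

Put $T=2bpM$. We first decode the code at a single node.

\begin{lemma}[One node]\label{lem:node}
Given $g\colon\F_d\times\Sigma_i\to\R_{\ge0}$, one can compute in $\poly(d^p,M)$ operations a list of at most $bd^{p-1}$ symbols such that every $y\in\F_2^M$ outside the list satisfies
\[
\E_a g\big(a,R_i(y,a)\big)\le T\,d^{-1+1/p_i}\Big(\E_a\sum_{\tau\in\Sigma_i}g(a,\tau)^{p_i}\Big)^{1/p_i}.
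\]
\end{lemma}

\begin{proof}
We may assume $g\neq0$ and scale it so that $\sum_{a,\tau}g(a,\tau)^{p_i}=1$. The inequality then reads $\sum_ag(a,R_i(y,a))\le T$.

For $1\le j\le b$, the set $S_j=\{g>2^{-j}\}$ has fewer than $2^{jp_i}$ points. Apply Lemma~\ref{lem:pv} to $S_j$ with $A=s=2^j\le d$, and let the list consist of all $y$ such that $P_y$ is found for some $j$. For any other $y$ and each $j$, fewer than $pM2^j$ of the points $(a,R_i(y,a))$ lie in $S_j$. Since $g\le1$, we have $g\le2^{-b}+\sum_{j=1}^b2^{-j}\mathbf 1_{S_j}$. Hence $\sum_ag(a,R_i(y,a))\le1+bpM\le T$.
\end{proof}

We measure weights on labels in a nested norm. For $g\colon\Sigma_1\times\dots\times\Sigma_i\to\R$, let $\|g\|=|g|$ if $i=0$. Otherwise let $\|g\|=\|\bar g\|$, where
\[
\bar g(\sigma)=\Big(\sum_{\tau\in\Sigma_i}|g(\sigma,\tau)|^{p_i}\Big)^{1/p_i}\qquad\text{for }\sigma\in\Sigma_1\times\dots\times\Sigma_{i-1}.
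\]

\begin{algo}[Forest Decoding]\label{algo:forest}\normalfont\ \\
\textbf{Input:} for every leaf $w$, a function $\omega_w\colon\Sigma_1\times\dots\times\Sigma_h\to\R_{\ge0}$ with $\|\omega_w\|\le1$.
\begin{enumerate}
\item For $i=h,\dots,1$, each $w\in W_{i-1}$ and each $\sigma\in\Sigma_1\times\dots\times\Sigma_{i-1}$:
\begin{enumerate}
\item Set $\omega_w(\sigma)=\big(\E_a\sum_\tau\omega_{wa}(\sigma,\tau)^{p_i}\big)^{1/p_i}$.
\item Add to $\Ll_w$ the list of Lemma~\ref{lem:node} for $g(a,\tau)=\omega_{wa}(\sigma,\tau)$.
\end{enumerate}
\item Run the decoder of $E$ on the lists $\Ll_w$, with empty lists at the unused positions of $V$.
\end{enumerate}
\end{algo}

\begin{theorem}[Soft Decoding of Forest Codes]\label{thm:soft}
Algorithm~\ref{algo:forest} finds every $z\in\Cc_1$ whose labels satisfy
\[
\E_{w\in W_h}\omega_w(x_w)>2\,T^h\prod_{i=1}^hd^{-1+1/p_i}.
\]
Its first step takes $|W_h|\poly(\rho,M)$ operations.
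\end{theorem}

\begin{proof}
Each list has at most $bd^{(p-1)h}\le d^{ph}\le\rho$ symbols, so the decoder of $E$ applies. The operation count follows from Lemma~\ref{lem:node} and~\eqref{eq:fit}.

We show by induction from the leaves that $\|\omega_w\|\le1$ at every node. Let $w\in W_{i-1}$, and let $\|\cdot\|'$ be the nested norm on $\Sigma_1\times\dots\times\Sigma_{i-1}$ with exponents $p_1/p_i,\dots,p_{i-1}/p_i$. These exponents are at least $1$, so $\|\cdot\|'$ obeys the triangle inequality. Also $\|g\|^{p_i}=\|g^{p_i}\|'$ for $g\ge0$. Therefore
\[
\|\omega_w\|^{p_i}=\big\|\E_a\bar\omega_{wa}^{\,p_i}\big\|'\le\E_a\big\|\bar\omega_{wa}^{\,p_i}\big\|'=\E_a\|\omega_{wa}\|^{p_i}\le1 .
\]

It follows that $\phi(w)=\omega_w(x_w)$ lies in $[0,1]$. Take $\theta_i=Td^{-1+1/p_i}$. Lemma~\ref{lem:node}, in the iteration with $\sigma=x_w$, shows that every exceptional node has $E_w(z)\in\Ll_w$. For $z$ as in the statement, Lemma~\ref{lem:prop} forces more than $K$ nodes to be exceptional. So the decoder of $E$ finds $z$.
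\end{proof}

In our applications every $p_i$ is $2$ or $p$, the integer $p$ is even, and the squared leaf weights are rational. The algorithm only compares $p_i$th powers of weights, so it can be run in exact rational arithmetic.

\section{Abstract List Decoding Framework}\label{sec:framework}

We now turn any block encoding into a binary code.

\begin{theorem}[List Decoding Theorem]\label{thm:frame}
Fix constants $\gamma\in(0,1)$ and $C\ge1$. Let $\eps$ be sufficiently small, let $\beta\in[\eps^2,\eps]$, and let $p\in[2,\Lambda]$ be an even integer. Put
\[
\rho=2^{3p\Lambda},\qquad L=2\lceil4/\gamma\rceil\rho^3 .
\]
Suppose $Y\colon\Cc_1\to(\F_2^D)^U$ is a $(\gamma,L)$-block encoding with $D\le\rho^C$. Then there is a linear map $\Enc\colon\Cc_1\to\F_2^N$ with the following properties.
\begin{itemize}
\item{[Efficient List Decoding]} Given $\tilde y\in\F_2^N$, one can find every $z$ with $\corr(\tilde y,\Enc(z))\ge\eps$ using $|U|\poly(\rho)$ operations and one call to the decoder of $Y$.
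\item{[Rate]} $\displaystyle N\le\frac{D|U|}{\beta\eps^{2+O(\alpha)}}\cdot\Big(\frac\beta{\eps^2}\Big)^{1/(p-1)}$.
\item{[Bias]} $\bias(\Enc(z))\le\beta$ for all $z\neq0$. In particular, $\Enc$ is injective.
\item{[Locality]} Each bit of $\Enc(z)$ is a sum of $\poly(\rho)$ bits of $Y(z)$. These sums depend only on the numerical parameters, and can be listed in time $\poly(|U|,\rho)$.
\end{itemize}
\end{theorem}

\subsection{Parameters and Encoding}\label{sec:params}

Let $E$ be the encoding of Lemma~\ref{lem:spread} with $J=3p\Lambda$. Since $J\le3\Lambda^2$ and $D\le\rho^C$, we have $M\le\poly(\Lambda)$ and $K\le\poly(\Lambda)\,D|U|$. Set
\[
b=\big\lceil\sqrt{\Lambda\log\Lambda}\,\big\rceil,\qquad d=2^b,\qquad T=2bpM,\qquad\Phi=6p\,T^{3\Lambda/b}.
\]
Both $d$ and $\Phi$ are $\eps^{-O(\alpha)}$. Let $h_1\ge1$ and $h_2\ge0$ be the least integers for which
\[
\mu:=d^{-(1-1/p)h_1}\le\frac{\eps^2}{\beta\Phi}\qquad\text{and}\qquad\nu:=d^{-h_2/2}\le\frac\beta\eps ,
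\]
and let $h=h_1+h_2$. By these inequalities and by minimality,
\begin{equation}\label{eq:munu}
\Phi\mu\nu\le\eps,\qquad\Phi\mu\nu^2\le\beta,\qquad\mu^{-1}\le d\,\Phi\beta/\eps^2,\qquad\nu^{-2}\le d\,(\eps/\beta)^2 .
\end{equation}
For small $\eps$ it follows that
\begin{equation}\label{eq:height}
d^h=\mu^{-p/(p-1)}\nu^{-2}\le(\mu\nu)^{-2}\le d^3\Phi^2\eps^{-2}\le\eps^{-3}.
\end{equation}
Hence $h\le3\Lambda/b$ and $6pT^h\le\Phi$. Moreover $d^{ph}\le\rho$, and $2Kd^h\le\rho D|U|$ because $\rho\ge\eps^{-6}$. So~\eqref{eq:fit} holds.

We use the forest code with $p_i=p$ for $i\le h_1$ and $p_i=2$ for $i>h_1$. Split the label of a leaf as $x_w=(x'_w,x''_w)$, where $x'_w$ holds the first $h_1$ entries. We regard $x''_w$ as a vector in $\F_2^{bh_2}$. The part $x'_w$ has $b(p-1)h_1$ bits. After padding with zeros we regard it as a vector in $\F_B^{p/2}$, where
\[
B=2^{\lceil2b(p-1)h_1/p\rceil},\qquad\text{so that}\qquad\mu^{-2}\le B\le2\mu^{-2}.
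\]
The binary encoding is
\[
\Enc(z)_{w,s,j}=\BCH(x'_w)_j+\langle s,x''_w\rangle\qquad\text{for }w\in W_h,\ s\in\F_2^{bh_2},\ j\in\F_B^* .
\]

\subsection{From Received Bits to Weights}

For a received word $\tilde y$, a leaf $w$, and $(v,\sigma)\in\F_B^{p/2}\times\F_2^{bh_2}$, define
\[
\hat y_w(v,\sigma)=\E_{s,j}(-1)^{\tilde y_{w,s,j}+\BCH(v)_j+\langle s,\sigma\rangle}.
\]
The next lemma is a vector-valued form of the moment bound in~\cite{GR08b}.

\begin{lemma}[Moment bound]\label{lem:moment}
For every leaf $w$, we have $\sum_v\big(\sum_\sigma\hat y_w(v,\sigma)^2\big)^{p/2}\le(2p)^{p/2}$.
\end{lemma}

\begin{proof}
Let $\xi_j(\sigma)=\E_s(-1)^{\tilde y_{w,s,j}+\langle s,\sigma\rangle}$. By Parseval's identity each $\xi_j$ is a unit vector in $\ell_2$, and
\[
\hat y_w(v,\cdot)=\frac1{B-1}\sum_j(-1)^{\BCH(v)_j}\xi_j .
\]
Expand $\E_v\big\|\sum_j(-1)^{\BCH(v)_j}\xi_j\big\|_2^p$ as a sum over tuples $(j_1,\dots,j_p)$. By Fact~\ref{fact:bch}, a term vanishes unless every index occurs an even number of times. There are at most $(p-1)!!\,(B-1)^{p/2}\le(p(B-1))^{p/2}$ such tuples, and each contributes at most $1$. There are $B^{p/2}$ choices of $v$, so the sum in the statement is at most $(pB/(B-1))^{p/2}\le(2p)^{p/2}$.
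\end{proof}

\subsection{Correctness of the Framework}

\begin{proof}[Proof of Theorem~\ref{thm:frame}]
\emph{List decoding.} Run Algorithm~\ref{algo:forest} with the weights $\omega_w=|\hat y_w|/\sqrt{2p}$, restricted to the possible labels. Lemma~\ref{lem:moment} gives $\|\omega_w\|\le1$. We have $\corr(\tilde y,\Enc(z))=\E_w\hat y_w(x'_w,x''_w)$. If this is at least $\eps$, then by~\eqref{eq:munu}
\[
\E_w\omega_w(x_w)\ge\frac{\Phi\mu\nu}{\sqrt{2p}}>2T^h\mu\nu=2T^h\prod_id^{-1+1/p_i}.
\]
So $z$ is found, by Theorem~\ref{thm:soft}. There are $|U|\poly(\rho)$ leaves, and each table $\hat y_w$ takes $\poly(\rho)$ operations to compute.

\emph{Bias.} Let $z\neq0$. The average of $(-1)^{\Enc(z)_{w,s,j}}$ over $s$ and $j$ is zero unless $x''_w=0$. By Fact~\ref{fact:bch}, its absolute value is at most $2p\mu$ unless $x'_w=0$ as well. Corollary~\ref{cor:zeros} with $g=h_2$ and with $g=h$, together with $d^{-h_1}\le\mu$, gives
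\[
\bias(\Enc(z))\le2p\mu\cdot2(M/d)^{h_2}+2(M/d)^h\le(4p+2)M^h\mu\nu^2\le\Phi\mu\nu^2\le\beta .
\]

\emph{Rate.} We have $N=dK\cdot d^h\cdot d^{h_2}(B-1)\le2dK\mu^{-3-1/(p-1)}\nu^{-4}$. By~\eqref{eq:munu},
\[
N\le D|U|\,\eps^{-O(\alpha)}\Big(\frac\beta{\eps^2}\Big)^{3+1/(p-1)}\Big(\frac\eps\beta\Big)^4=\frac{D|U|}{\beta\eps^{2+O(\alpha)}}\Big(\frac\beta{\eps^2}\Big)^{1/(p-1)}.
\]

\emph{Locality.} A bit of $\Enc(z)$ is a linear function of $h$ symbols of $E(z)$, and so of at most $2\lceil4/\gamma\rceil\rho hD$ bits of $Y(z)$. The construction needs only the graphs of Fact~\ref{fact:ram} and irreducible polynomials of degree $\poly(\rho)$.
\end{proof}

\section{Instantiation I: Direct Sum Lifting of Any Base Code}\label{sec:inst1}

The main result of this section is the formal version of Theorem~\ref{thm:intro}.

\begin{theorem}[Direct Sum Lifting on Forests]\label{thm:main}
Fix $\delta\in(0,1/2)$. Let $\eps$ be sufficiently small, let $\beta\in[\eps^2,\eps]$, and let $p\in[2,\Lambda]$ be an even integer. There is $k=\eps^{-O(p)}$ such that for every $n\ge k$ one can construct, in deterministic time $\poly(n)$, a multiset $X$ of subsets of $[n]$ of size at most $k$ with the following property. If a linear code $\Cc_1\subseteq\F_2^n$ of rate $r_1$ is $\delta$-decodable in time $f(n)$, then $\Cc=\dsum_X(\Cc_1)$ satisfies:
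\begin{itemize}
\item{[Efficient List Decoding]} The codewords of $\Cc$ within distance $(1-\eps)/2$ of any given word can be listed in randomized time $2^k\big(\widetilde O(n)+f(n)\big)$.
\item{[Rate]} The rate of $\Cc$ is at least $r_1\cdot\beta\eps^{2+O(\alpha)}\cdot(\eps^2/\beta)^{1/(p-1)}$.
\item{[Bias]} The bias of $\Cc$ is at most $\beta$.
\end{itemize}
\end{theorem}

For the largest permitted $p$, the last factor in the rate is $\Omega(1)$, which gives Theorem~\ref{thm:intro}. For $\beta=\eps^2$ that factor equals $1$. So in Corollary~\ref{cor:gv} we may take $p=2$ and $k=\poly(1/\eps)$.

\subsection{A Block Encoding from the Stars of an Expander}

Let $\gamma=\delta/100$ and $L\ge2$. Let $D$ be the least power of two that is at least $4(4L/\gamma)^4$, and assume $n\ge D$. Take the graph of Fact~\ref{fact:ram} with $n_1=\lceil n/D\rceil$. It has $n'=n_1D\le2n$ edges, and $\lambda\le(\gamma/4L)^2$. Write $z\in\Cc_1$, padded with zeros, on the edges. Let $U$ be the set of all $2n_1$ vertices, and let $Y_u(z)$ be the $D$ bits on the edges at $u$. Then $D|U|\le4n$.

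\begin{lemma}[cf.~\cite{ST25,JS25}]\label{lem:stars}
The map $Y$ is a $(\gamma,L)$-block encoding. Its decoder is randomized, takes time $2^{\poly(L)}(\widetilde O(n)+f(n))$, and outputs at most $2^{\poly(L)}$ codewords.
\end{lemma}

A nonzero codeword is nonzero on more than $\delta n'/2$ edges, and hence at more than a $\delta/2>\gamma$ fraction of the vertices. It remains to give the decoder.

Write the words in the list at $u$ as vectors $g\in\{\pm1\}^D$, and set
\[
\mat A_u=\frac1D\sum_ggg^\top,\qquad\mat Q_u=\mat A_u(\mat A_u+\gamma\mat I)^{-1}.
\]
Then $0\preceq\mat Q_u\preceq\mat I$ and $\mat Q_u\preceq\mat A_u/\gamma$, so the diagonal entries of $\mat Q_u$ are at most $L/(\gamma D)$. Let $\mat Q$ and $\mat Q'$ be the direct sums of the $\mat Q_u$ over the left vertices and over the right vertices. Both act on $\R^{n'}$. Let $\mat S=(\mat Q+\mat Q')/2$, whose eigenvalues lie in $[0,1]$.

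\begin{claim}[Solutions are near the top eigenspace]\label{claim:near}
Suppose $Y_u(z)$ is in its list for all but at most $\gamma|U|$ vertices. Let $\hat z$ be the unit vector with entries $(-1)^{z_e}/\sqrt{n'}$. Then $\hat z^\top(\mat I-\mat S)\hat z\le2\gamma$.
\end{claim}

\begin{proof}
For $g$ in the list at $u$,
\[
g^\top(\mat I-\mat Q_u)g=\gamma\,g^\top(\mat A_u+\gamma\mat I)^{-1}g\le\gamma\,g^\top(gg^\top/D+\gamma\mat I)^{-1}g\le\gamma D .
\]
For any other $g\in\{\pm1\}^D$ the left side is at most $D$. Summing over the vertices gives $2n'\,\hat z^\top(\mat I-\mat S)\hat z\le2\gamma D|U|=4\gamma n'$.
\end{proof}

\begin{claim}[The top eigenspace is small]\label{claim:rank}
At most $(4L/\gamma)^4$ eigenvalues of $\mat S$ are at least $3/4$.
\end{claim}

\begin{proof}
Suppose there are $r\ge1$ such eigenvalues, and let the columns of $\mat F\in\R^{n'\times r}$ be orthonormal eigenvectors for them. A column $\psi$ with eigenvalue $\kappa$ satisfies $4\kappa^2=\|\mat Q\psi+\mat Q'\psi\|^2\le2\kappa+2\langle\mat Q\psi,\mat Q'\psi\rangle$. So $\langle\mat Q\psi,\mat Q'\psi\rangle\ge3/8$, and in the Frobenius inner product $\langle\mat Q\mat F,\mat Q'\mat F\rangle\ge3r/8$.

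Let $\mat F_u$ consist of the rows of $\mat F$ for the edges at $u$. Define
\[
\mat R_u=\mat F_u^\top\mat Q_u\mat F_u\succeq0,\qquad t_u=\tr\mat R_u,\qquad\xi_u=\mat R_u/\sqrt{t_u},
\]
with $\xi_u=0$ if $t_u=0$. Summing over either side of the graph, we have $\sum_u\mat R_u\preceq\mat I$, and therefore $\sum_u\|\xi_u\|^2\le\sum_ut_u\le r$. Using $0\le\langle\mat R_u,\mat R_{u'}\rangle\le t_ut_{u'}$ and then Cauchy--Schwarz,
\[
\Big\|\sum_u\xi_u\Big\|^2\le\sum_{u,u'}\langle\mat R_u,\mat R_{u'}\rangle^{1/2}\le n_1\Big\|\sum_u\mat R_u\Big\|\le n_1\sqrt r .
\]
So~\eqref{eq:eml} gives $\frac1D\sum_{uv}\langle\xi_u,\xi_v\rangle\le\sqrt r+\lambda r$.

For an edge $e=uv$, let $\mathbf 1_e$ be the corresponding basis vector. The inner product of the rows $e$ of $\mat Q\mat F$ and $\mat Q'\mat F$ is
\[
(\mat Q_u^{1/2}\mathbf 1_e)^\top\big(\mat Q_u^{1/2}\mat F_u\mat F_v^\top\mat Q_v^{1/2}\big)(\mat Q_v^{1/2}\mathbf 1_e)\le\frac L{\gamma D}\,\langle\mat R_u,\mat R_v\rangle^{1/2},
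\]
because the middle matrix has Frobenius norm $\langle\mat R_u,\mat R_v\rangle^{1/2}$. Now $\langle\mat R_u,\mat R_v\rangle=\sqrt{t_ut_v}\,\langle\xi_u,\xi_v\rangle$. Summing over the edges and applying Cauchy--Schwarz,
\[
\frac{3r}8\le\frac L\gamma\Big(\frac1D\sum_{uv}\sqrt{t_ut_v}\Big)^{1/2}\Big(\frac1D\sum_{uv}\langle\xi_u,\xi_v\rangle\Big)^{1/2}\le\frac L\gamma\sqrt r\,\big(\sqrt r+\lambda r\big)^{1/2}.
\]
Thus $r^{-1/2}+\lambda\ge2(\gamma/4L)^2$. The claim follows from $\lambda\le(\gamma/4L)^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stars}]
Let $\pi(\kappa)=\Pr[\mathrm{Bin}(t,\kappa)\ge13t/16]$, a polynomial of degree $t$ that maps $[0,1]$ to $[0,1]$. By Hoeffding's inequality, some $t=O(\log n)$ makes $\pi\le1/n'$ on $[0,3/4]$ and $\pi\ge1-1/n'$ on $[7/8,1]$.

In one trial we draw a standard Gaussian $\mathbf g\in\R^{n'}$ and compute $\pi(\mat S)\mathbf g$ up to $\ell_2$ error $\sqrt\gamma$. We then take signs, discard the padding, and run the decoder of $\Cc_1$. This needs $\poly\log n$ multiplications by $\mat S$ with $\poly\log n$ bits of precision. So a trial takes time $\poly(L)\widetilde O(n)+f(n)$.

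Let $z$ be as in Claim~\ref{claim:near}. Let $\Pi$ be the projection onto the eigenvectors of $\mat S$ with eigenvalue at least $3/4$, and let $r$ be its rank. The events
\[
\|\Pi(\mathbf g-\hat z)\|\le\sqrt\gamma\qquad\text{and}\qquad\|(\mat I-\Pi)\mathbf g\|^2\le2n'
\]
are independent. They have probabilities at least $(\gamma/r)^{O(r)}$ and $1/2$. By Claim~\ref{claim:rank}, both hold with probability at least $\eta=2^{-\poly(L)}$. By Claim~\ref{claim:near}, the component of $\hat z$ on eigenvalues below $7/8$ has norm at most $4\sqrt\gamma$. When both events hold,
\begin{align*}
\|\pi(\mat S)\mathbf g-\hat z\|&\le\|\pi(\mat S)\Pi(\mathbf g-\hat z)\|+\|\pi(\mat S)(\mat I-\Pi)(\mathbf g-\hat z)\|+\|(\mat I-\pi(\mat S))\hat z\|\\
&\le\sqrt\gamma+\frac{\sqrt{2n'}+1}{n'}+\Big(4\sqrt\gamma+\frac1{n'}\Big)\le6\sqrt\gamma,
\end{align*}
where the last step uses $n'\ge D$. The computed vector is then within $7\sqrt\gamma$ of $\hat z$. So at most $49\gamma n'<\delta n$ signs are wrong, and the trial returns $z$.

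A trial returns at most one codeword, so there are at most $1/\eta$ such $z$. By a union bound, $O(\eta^{-2})$ trials find all of them with probability $0.99$.
\end{proof}

\subsection{Instantiating the Framework}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:frame} to the block encoding of Lemma~\ref{lem:stars}. Here $L=O(\rho^3)$, so $D=O(\rho^{12})\le\rho^{13}$ for small $\eps$, and $\rho=\eps^{-O(p)}$. Every bit of $Y(z)$ is a bit of $z$ or is zero. By locality, $\Enc=\dsum_X$ for a multiset $X$ of sets of size $\poly(\rho)$ that does not depend on $\Cc_1$. The bias bound is immediate, and the rate bound follows from $D|U|\le4n$. The decoder outputs $2^{\poly(\rho)}$ candidates, and each can be encoded and compared with the received word in time $n\poly(\rho)$. We take $k$ to be a sufficiently large power of $\rho$.
\end{proof}

\section{List Decoding over Large Alphabets}\label{sec:large}

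The forest code can also be used without the binary inner code.

\begin{corollary}\label{cor:large}
Fix $\delta\in(0,1/2)$, and let $\eps$ be sufficiently small. There is $k=\poly(1/\eps)$ such that every linear code $\Cc_1\subseteq\F_2^n$ with $n\ge k$ and rate $r_1$ that is $\delta$-decodable in time $f(n)$ has an explicit $\F_2$-linear encoding with the following properties.
\begin{itemize}
\item{[Efficient List Decoding]} It can be list decoded up to radius $1-\eps$ in randomized time $2^k(\widetilde O(n)+f(n))$.
\item{[Rate]} The rate is at least $r_1\eps^{2+O(\alpha)}$.
\item{[Distance and Alphabet]} The distance is at least $1-\eps^2$, and the alphabet has size $\eps^{-2-O(\alpha)}$.
\end{itemize}
\end{corollary}

\begin{proof}
Take the forest code from the proof of Theorem~\ref{thm:main} with $p=2$ and $\beta=\eps^2$. Its alphabet has size $d^h\le d^3\Phi^2\eps^{-2}$ by~\eqref{eq:height}, and its length is $dKd^h$. This gives the alphabet size and the rate. Here $\mu\nu=d^{-h/2}$, so~\eqref{eq:munu} gives $2T^hd^{-h/2}<\eps$. By Corollary~\ref{cor:zeros}, a nonzero codeword vanishes on at most a $2(M/d)^h\le\eps^2$ fraction of the leaves. To decode, let $\omega_w$ be the indicator of the symbol received at $w$, and apply Theorem~\ref{thm:soft}.
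\end{proof}

\section{Instantiation II: Fully Polynomial Time}\label{sec:inst2}

The decoder of Lemma~\ref{lem:stars} is exponential in $L$, which is affordable when $1/\eps$ is at most a small power of $\log n$. In the remaining range, blocks of about $\log n$ bits are short enough for Theorem~\ref{thm:frame}, and we can use a Parvaresh--Vardy code as the block encoding.

\begin{theorem}[Fully Polynomial Time]\label{thm:poly}
Fix $\zeta>0$. For all $n\ge1$, $\eps\in(0,1/2)$ and $\beta\in[\eps^2,\eps]$ there is a binary linear code of dimension $n$ with the following properties.
\begin{itemize}
\item{[Efficient List Decoding]} It can be list decoded up to radius $(1-\eps)/2$ in randomized time $\poly(n/\eps)$.
\item{[Explicit Construction]} A generator matrix can be computed in deterministic time $\poly(n/\eps)$.
\item{[Rate and Bias]} The length is $O\big(n/(\beta\eps^{2+\zeta})\big)$, and the bias is at most $\beta$.
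\end{itemize}
\end{theorem}

\begin{proof}
We may assume that $\eps$ is at most a constant $\eps_0$ depending on $\zeta$. For larger $\eps$ we use the code with parameters $\eps_0$ and $\beta=\eps_0^2$. Let $p$ be the least even integer with $p\ge1+2/\zeta$, so that $\rho=2^{3p\Lambda}=\poly(1/\eps)$. Whenever $D|U|\le n\poly(\Lambda)$, the length in Theorem~\ref{thm:frame} is at most $n/(\beta\eps^{2+\zeta})$. Let $C$ be a constant such that $k\le\rho^C$ in Theorem~\ref{thm:main}, for the value of $\delta$ that Spielman's codes~\cite{Spi96} achieve.

If $\rho^C\le\log n$, apply Theorem~\ref{thm:main} to a Spielman code of dimension $n$ and length $O(n)$. Since $2^k\le n$, decoding takes polynomial time.

Now suppose $\rho^C>\log n$. Take $\Cc_1=\F_2^n$ and $\gamma=1/2$, and let $L$ be as in Theorem~\ref{thm:frame}. Set
\[
m=2\lceil\log L\rceil+4,\qquad b_0=\lceil\log(4(m+1)n)\rceil,\qquad k_0=\lceil n/b_0\rceil+1 .
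\]
Choose $U\subseteq\F_{2^{b_0}}$ of size $2(m+1)k_0$. Read $z$, padded with zeros, as a polynomial $P$ of degree less than $k_0$ over $\F_{2^{b_0}}$. Let $Y_u(z)=\PV_{k_0,m,2}(P,u)$, padded to $D<2mb_0$ bits with $D$ a power of two.

A nonzero $z$ has fewer than $k_0<|U|/2$ zero blocks. Lists of size $L$ contain at most $2(m+1)k_0L<k_02^m$ points in total. So Lemma~\ref{lem:pv}, with $A=k_0$ and $s=2$, finds all $z$ with at least $(m+1)k_0=|U|/2$ correct lists in time $\poly(n,L)$. Hence $Y$ is a $(1/2,L)$-block encoding. Since $m=O(\Lambda)$, we have $D|U|\le4m(m+1)(n+2b_0)\le n\poly(\Lambda)$. Since $\log n<\rho^C$, we have $D\le\rho^{C+1}$. Theorem~\ref{thm:frame} now gives the code.
\end{proof}

\appendix

\section{A Limitation of Concatenation}\label{app:limit}

The following Singleton-type argument justifies the claim in Remark~\ref{rem:short}.

\begin{lemma}
Let $\Cc\subseteq\F_2^N$ be a linear code of rate $r>0$ and bias at most $\beta$. Suppose the coordinates are partitioned into groups of size $N_0$, and the restriction of $\Cc$ to each group has rate at most $r_0$. Then
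\[
r\le2r_0\big(\beta+2^{-rN/2}+N_0/N\big).
\]
\end{lemma}

\begin{proof}
Choose $t=\lfloor rN/(2r_0N_0)\rfloor$ of the groups, which is possible because $r\le r_0$. The codewords that vanish on them form a subspace of dimension at least $rN/2$. For a uniformly random $y$ in this subspace, $\E(-1)^{y_i}$ is $0$ or $1$ for every $i$, and it is $1$ on the chosen groups. Therefore $tN_0/N\le\E\bias(y)\le\beta+2^{-rN/2}$. Finally, $r/(2r_0)\le(t+1)N_0/N$.
\end{proof}

The list decoding capacity at radius $(1-\eps)/2$ is $\Theta(\eps^2)$. So a family of linear concatenated codes of bias $\beta$, with inner length $o(N)$ and inner rate below this capacity, has rate $O(\beta\eps^2)+o_N(1)$. The codes of Theorem~\ref{thm:main} are of this kind: the group of bits at a leaf has size $d^{h_2}(B-1)\ge\Phi^2/(2\eps^2)$ and dimension at most $3p\Lambda$. Within this class, the rate in Theorem~\ref{thm:intro} is therefore optimal up to a factor $\eps^{o(1)}$ for every $\beta\in[\eps^2,\eps]$.

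\end{document}
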